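\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{The Type Problem for Fractional Brownian Motion\\ on Manifolds}
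\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when fractional Brownian motion, rolled onto a Riemannian manifold by the rough Cartan development, is recurrent. The manifold is assumed to have bounded geometry, no flat factor, and holonomy which does not degenerate at infinity. For every Hurst parameter $H\in(1/4,1)$, the process is then recurrent exactly when Brownian motion is, and otherwise it tends to infinity. Its Green operators, capacities and occupation times are comparable to the Brownian ones. On covering spaces it travels a distance of order $\sqrt t$ if the deck group has polynomial growth, and it escapes linearly if the group is non-amenable. Thus curvature removes the dependence on $H$ which governs these questions in Euclidean space.
\end{abstract}

\tableofcontents

\section{Introduction}

Cartan's development rolls a Riemannian manifold $M$ along a curve in Euclidean space. Applied to Brownian motion, it gives the Eells--Elworthy--Malliavin construction of Brownian motion on $M$. The rough paths of Lyons \cite{Ly} make this construction pathwise. Cass, Driver and Litterer \cite{CDL} built a theory of rough paths on manifolds that culminates in a rough rolling map, and they proposed it as a basis for studying fractional Brownian motion (fBM) on manifolds. Since fBM with Hurst parameter $H>1/4$ lifts to a rough path \cite{CQ}, it can indeed be rolled. For compact manifolds this definition already appears in Baudoin and Coutin \cite[Remark 4.3]{BC}.

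The first global question about a random motion on a non-compact manifold is its \textit{type}: is it recurrent or transient? For Brownian motion this question is at the origin of a large theory. Brownian motion is recurrent exactly when $M$ is \textit{parabolic}, that is, when compact sets have zero capacity. Kakutani \cite{Ka} related this to the conformal type of a surface, and Lyons and Sullivan \cite{LS} and Varopoulos (see \cite{VSC}) related it to the deck group of a covering. See \cite{Gr} for a survey. Fractional Brownian motion in $\R^d$ obeys a different rule: it is recurrent if $Hd<1$ and transient if $Hd>1$. One might therefore expect a separate potential theory on $M$ for each value of $H$.

To our knowledge no criterion for the type of rolled fBM on a general curved manifold has been available for any $H\neq1/2$. The process is neither Markov nor a semimartingale, so it has no generator or Dirichlet form. The long time theory of equations driven by fBM, due to Hairer \cite{Ha}, Hairer and Pillai \cite{HP}, and Deya, Panloup and Tindel \cite{DPT}, concerns confined systems with a stationary probability law. The recent paper of Cont \cite{Co} carries fBM to a manifold by the exponential map, which produces a different process.

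We show that on a curved manifold there is just one potential theory, the Brownian one. Our hypothesis is that $M$ is \textit{uniformly curved} (Definition \ref{def.uc}). It holds for regular covers of compact manifolds with compact holonomy and no flat factor. It also holds for every orientable surface of bounded geometry which does not contain arbitrarily large, arbitrarily flat balls. No symmetry of $M$ is required. Let $x_t$ be rolled fBM and $T_tf(x)=\E_xf(x_t)$. The main result, Theorem \ref{the.type}, states that for every $H\in(1/4,1)$ and every starting point,
\[
x_t\text{ is almost surely recurrent}\iff M\text{ is parabolic},
\]
and that otherwise $x_t\to\infty$ almost surely. Its quantitative form is Theorem \ref{the.green}: uniformly in $0<\lambda\le1$,
\[
\sum_{n\ge0}(1+\lambda)^{-n-1}T_n\ \asymp\ I+(\lambda-\Delta)^{-1}
\]
as quadratic forms on $L^2(M)$. For example, fBM with $H=0.9$ is transient in the plane, but it is recurrent for every non-flat doubly periodic metric on the plane. With $H=0.3$ it is recurrent in $\R^3$, but it is transient for every triply periodic metric with holonomy $SO(3)$.

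The reason is that the memory of fBM acts as a slowly varying drift whose direction is fixed in the moving frame. Curvature rotates the frame, and the drift averages out. To make this precise we split off a finite dimensional independent part of the noise on each unit time interval. Given the remaining noise, the frame is a volume preserving Markov chain in a strongly correlated random environment. We prove that the Dirichlet form of this chain controls spatial oscillations even though most steps of the chain may be degenerate, and that the chain satisfies a sector condition against functions of position. The second fact comes from a deterministic inequality for the rolling map along an arbitrary rough path (Theorem \ref{the.sector}).

Several ingredients are borrowed. Markov chains in random environments are treated in \cite{Cog}. The passage from controllability to a Doeblin condition is classical, see \cite{Sh}. The resolvent method and the sector condition come from Kipnis and Varadhan \cite{KV} and the later work described in \cite{KLO}. Comparisons between non-reversible and reversible Markov processes with centred drift appear in Osada \cite{Os}, Mathieu \cite{Ma}, and Gaudilli\`ere and Landim \cite{GL}. We also use the discretization of Kanai \cite{Kan}, the argument of Nash \cite{Na}, and a Gaussian H\"older inequality of Chen, Dafnis and Paouris \cite{CDP}. We do not obtain pointwise two-sided heat kernel bounds, and we do not treat manifolds that become flat at infinity.

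The paper is organized as follows. Section \ref{sec.2} fixes notation and defines uniformly curved manifolds. Section \ref{sec.3} contains the deterministic estimates. In Section \ref{sec.4} we construct the Markov chain and prove the two inequalities on which everything else rests, see Theorem \ref{the.key}. Section \ref{sec.5} compares Green operators and capacities and solves the type problem. Section \ref{sec.6} gives rates of escape, with the consequences for covering spaces collected in Corollary \ref{cor.cover}. Appendix \ref{app.A} contains the Gaussian estimates and Appendix \ref{app.B} a controllability argument.

\section{Background Results}\label{sec.2}

In this section we recall what is needed about rough paths and rolling, and we state the geometric hypothesis. Positive constants $c,C$ may change from line to line. They depend only on $M$ and $H$, and on the auxiliary choices fixed below, unless a subscript indicates otherwise.

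\subsection{Basic notations}

Fix $H\in(1/4,1)$ and $p\in(3,4)$ with $p>1/H$. Let $G_p$ be the space of geometric $p$-rough paths in $\R^d$ over $[0,1]$, with the $p$-variation topology. For $\w\in G_p$ and a word $I$ of length at most $3$, we write $\w^I_{s,t}$ for the corresponding iterated integral. Using the homogeneous norm, put
\[
\varpi(s,t):=\|\w\|^p_{p\text{-var};[s,t]},\qquad \nu(\w):=1+\varpi(0,1).
\]
The translate of $\w$ by a path $h$ of bounded variation is denoted by $\w+h$. It is continuous in $(\w,h)$, and $\nu(\w+h)\le C(\nu(\w)+|h|_{1\text{-var}}^p)$, see \cite[Section 9.4]{FV}.

Let $Z$ be a two-sided fBM in $\R^d$. The lifts of its dyadic piecewise linear interpolations converge almost surely to a geometric rough path $\mathbf Z$. On $[0,1]$, the variable $\nu(\mathbf Z)$ has moments of all orders, and the zero rough path lies in the support of $\mathbf Z$. For these facts see \cite{CQ} and \cite[Chapter 15]{FV}.

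\subsection{Rolling}

Throughout, $M$ is a connected complete Riemannian manifold of dimension $d\ge2$ with \textit{bounded geometry}: its injectivity radius is positive and all covariant derivatives of the curvature, including the curvature itself, are bounded. Balls in $M$ are denoted by $B(x,r)$.

Fix an orthonormal frame. Let $G\subset O(d)$ be the holonomy group at this frame, which we assume to be compact. Let $\pi:N\to M$ be the holonomy bundle, that is, the set of frames obtained from the given one by parallel translation. It is a principal $G$-bundle. The standard horizontal vector fields $V_1,\dots,V_d$, with $\pi_*V_i(u)=ue_i$, are tangent to $N$.

Let $m$ be the measure on $N$ given by Riemannian volume on the base and normalized Haar measure on the fibres. We identify functions on $M$ with their pullbacks to $N$, which preserves $L^2$ norms. Each $V_i$ preserves $m$. Indeed, $m$ is the volume of the coframe formed by the canonical form and the connection form, and by the structure equations the Lie derivative along $V_i$ maps components of either form to combinations of components of the other.

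The rolling map of \cite[Section 6]{CDL} is the flow $\Phi_{s,t}=\Phi_{s,t}(\cdot,\w)$ of
\begin{equation}\label{equ.roll}
du=\sum_{i=1}^dV_i(u)\,d\w^i .
\end{equation}
For $p\ge3$ we solve this equation in charts by \cite[Chapter 10]{FV}. We abbreviate $\Phi_{0,1}$ to $\Phi$.

\begin{notation}
For $j=1,2,3$ and $f\in C^\infty(M)$ let
\[
A^j_{s,t}:=\sum_{i_1,\dots,i_j}\w^{i_1\dots i_j}_{s,t}\,V_{i_1}\cdots V_{i_j},\qquad
f^\sharp(x):=\max_{1\le j\le5}\ \sup_{B(x,1)}|\nabla^jf| .
\]
Adjoints are taken in $L^2(m)$, so that $V_i^*=-V_i$.
\end{notation}

\begin{lemma}\label{lem.flow}
Solutions of Eq.\ (\ref{equ.roll}) do not explode, and $\Phi_{s,t}$ is a homeomorphism of $N$ preserving $m$. There is $\varepsilon_0\in(0,1]$ such that, if $\varpi(s,t)\le\varepsilon_0$, then $\dist(\pi\Phi_{s,t}u,\pi u)\le1$ and
\begin{equation}\label{equ.euler}
\Big|f\circ\Phi_{s,t}-f-\sum_{j=1}^kA^j_{s,t}f\Big|\le C\varpi(s,t)^{(k+1)/p}f^\sharp
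\end{equation}
for $0\le k\le3$ and $f\in C^\infty(M)$. The same holds for $\Phi_{s,t}^{-1}$, with $(A^j_{s,t})^*$ in place of $A^j_{s,t}$.
\end{lemma}

\begin{proof}
Normal coordinates and radial parallel translation give charts of $N$ of uniform size, in which all derivatives of the $V_i$ are uniformly bounded. In these charts the displacement bound is the usual a priori estimate, and Eq.\ (\ref{equ.euler}) is the Euler estimate \cite[Corollary 10.15]{FV} combined with Taylor's formula for $f$. Since $\varepsilon_0$ is uniform, there is no explosion. Invariance of $m$ holds for smooth drivers and passes to the limit. The inverse flow is driven by the time reversal of $\w$, whose operators are the $(A^j_{s,t})^*$.
\end{proof}

We call an interval \textit{short} if $\varpi(s,t)\le\varepsilon_0$. As $\varpi$ is a control, $[0,1]$ can be divided into at most $C\nu(\w)$ short intervals.

\begin{definition}[Rolled fBM]
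For $u\in N$ put $u_t:=\Phi_{0,t}(u,\mathbf Z)$. The process $x_t:=\pi u_t$ is \textbf{fractional Brownian motion on $M$}. Since the law of $Z$ is invariant under $O(d)$, the law of $(x_t)$ depends only on $x=\pi u$. We denote it by $\PP_x$ and set $T_tf(x):=\E_xf(x_t)$.
\end{definition}

\subsection{Uniformly curved manifolds}

By the Cheeger--Gromov compactness theorem (see \cite{Ham}), every sequence $u_n\in N$ has a subsequence along which $(M,u_n)$ converges smoothly on compact sets to a complete manifold with a marked frame, $(M',u')$. Parallel translation converges too. Hence $N$ converges to a parallel $G$-bundle $N'$ through $u'$, and the holonomy group of $M'$ at $u'$ is contained in $G$.

\begin{definition}\label{def.uc}
We say $M$ is \textbf{uniformly curved} if $G$ is compact, its identity component fixes no non-zero vector, and every limit $(M',u')$ has holonomy group $G$.
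\end{definition}

By de Rham's theorem, the condition on fixed vectors says that the universal cover of $M$ has no Euclidean factor.

\begin{example}\label{exa.cover}
Let $M_0$ be compact, with compact holonomy group and with no Euclidean factor in its universal cover. Then every regular Riemannian cover $M$ of $M_0$ is uniformly curved. Indeed, $G$ lies between the restricted and the full holonomy groups of $M_0$, so it is compact. Every limit is isometric to $M$, and a compact Lie group is not conjugate to a proper subgroup of itself. The same argument applies to simply connected homogeneous spaces without Euclidean factor.
\end{example}

\begin{example}\label{exa.surface}
Let $M$ be orientable. Suppose there are $R,c>0$ such that every ball of radius $R$ contains a point where all eigenvalues of the curvature operator have modulus at least $c$. By the Ambrose--Singer theorem, $M$ and all its limits have holonomy $SO(d)$, so $M$ is uniformly curved. For a surface, the condition is that the Gauss curvature has modulus at least $c$ somewhere in each ball of radius $R$.
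\end{example}

\textit{From now on $M$ is uniformly curved.}

\section{Energy Estimates for the Rolling Map}\label{sec.3}

This section is deterministic. Subsection \ref{sub.3.1} introduces an energy that measures oscillation at unit scale. Subsection \ref{sub.3.2} proves the sector inequality and states the controllability estimate.

\subsection{Energy at unit scale}\label{sub.3.1}

Norms and inner products without subscripts are those of $L^2$.

\begin{notation}
Let $\Lambda:=\{(u,u')\in N^2:\dist(\pi u,\pi u')\le1\}$ and
\[
[v]^2:=\iint_\Lambda|v(u)-v(u')|^2\,m(du)\,m(du').
\]
\end{notation}

\begin{lemma}[Smoothing]\label{lem.smooth}
For $v,\tilde v\in L^2(N)$ and $\varphi\in H^1(M)$,
\begin{equation}\label{equ.elem}
[v]\le C\|v\|,\qquad[\varphi]\le C\|\nabla\varphi\|,\qquad
[v]^2\le C\iint_\Lambda|v(u)-\tilde v(u')|^2\,dm\,dm .
\end{equation}
There is a linear map $S:L^2(N)\to C^\infty(M)$, bounded in the $L^1$ and $L^2$ norms, such that
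\begin{equation}\label{equ.S}
\|v-Sv\|+\|(Sv)^\sharp\|\le C[v],
\end{equation}
and such that $Sv(x)=1$ whenever $v=1$ on $\pi^{-1}B(x,1)$.
\end{lemma}

\begin{proof}
Balls of a fixed radius have volume bounded above and below, and they satisfy a uniform Poincar\'e inequality. This gives the first two inequalities. For the third, compare $v(u)$ and $v(u'')$, where $(u,u'')\in\Lambda$, through $\tilde v(u')$. Then average over the $u'$ lying above the ball of radius $1/2$ about a midpoint of $\pi u$ and $\pi u''$.

Take a maximal $1/4$-separated set $\{z_\alpha\}$ in $M$, and a partition of unity $\chi_\alpha$ supported in $B(z_\alpha,1/2)$ with uniformly bounded derivatives. Let $v_\alpha$ be the mean of $v$ over $\pi^{-1}B(z_\alpha,1/2)$ and set $Sv:=\sum_\alpha v_\alpha\chi_\alpha$. The variance of $v$ on this set is bounded by the local contribution to $[v]^2$. By chaining, so is $|v_\alpha-v_\beta|^2$ for $\dist(z_\alpha,z_\beta)\le4$. Now use $v-Sv=\sum\chi_\alpha(v-v_\alpha)$, the identity $\nabla^jSv=\sum(v_\alpha-v_\beta)\nabla^j\chi_\alpha$ for $j\ge1$, and the bounded overlap of the balls.
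\end{proof}

Write $U_{s,t}v:=v\circ\Phi_{s,t}$. These operators are unitary on $L^2(N)$, and $U_{s,t}=U_{s,r}U_{r,t}$ for $s\le r\le t$.

\begin{lemma}[Transport]\label{lem.transport}
For $0\le s\le t\le1$,
\[
\|U_{s,t}^{\pm1}v-v\|+[U_{s,t}^{\pm1}v]\le C\nu(\w)[v].
\]
On a short interval the factor $\nu(\w)$ may be omitted.
\end{lemma}

\begin{proof}
On a short interval, $\|U^{\pm1}v-v\|\le2\|v-Sv\|+C\|(Sv)^\sharp\|\le C[v]$ by Eqs.\ (\ref{equ.euler}) and (\ref{equ.S}). In general, telescope over short intervals and use unitarity. Finally, $[U^{\pm1}v]\le[v]+C\|U^{\pm1}v-v\|$.
\end{proof}

\subsection{The sector inequality and controllability}\label{sub.3.2}

Lemma \ref{lem.transport} bounds $\langle v,U_{0,1}f-f\rangle$ by $C\nu(\w)\|v\|[f]$. The next theorem replaces $\|v\|$ by $[v]$. In Euclidean space, where $\Phi$ is a translation, this is false.

\begin{theorem}[Sector inequality]\label{the.sector}
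For all $\w\in G_p$ and $v,f\in L^2(N)$,
\[
|\langle v,f\circ\Phi-f\rangle|\le C\nu(\w)^2\,[v]\,[f].
\]
\end{theorem}

\begin{proof}
\textbf{Step 1.} Put $\psi=Sv$, $\varphi=Sf$ and $\kappa=\|\psi^\sharp\|\,\|\varphi^\sharp\|$. For $s\le t$ in a short interval let
\[
a_{s,t}:=\langle\psi,(U_{s,t}-I)\varphi\rangle,\qquad
b_{s,t}:=\sum_{j=1}^3\langle\psi,A^j_{s,t}\varphi\rangle .
\]
We claim that $|a_{s,t}|\le C\kappa$.

The average of $V_i\varphi(u)=d\varphi(ue_i)$ over a fibre is $d\varphi(u\int_Gge_i\,dg)$. This vanishes because $G$ fixes no non-zero vector. Since $\psi$ is constant on fibres, $\langle\psi,V_i\varphi\rangle=0$. In the terms with $j=2,3$ we move one vector field onto $\psi$. Hence $|b_{s,t}|\le C\kappa$.

For $s\le r\le t$, the flow property and Chen's identity give
\begin{align*}
a_{s,t}-a_{s,r}-a_{r,t}&=\langle(U_{s,r}^*-I)\psi,\,(U_{r,t}-I)\varphi\rangle,\\
b_{s,t}-b_{s,r}-b_{r,t}&=\sum_{i,j\ge1,\ i+j\le3}\langle(A^i_{s,r})^*\psi,\,A^j_{r,t}\varphi\rangle .
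\end{align*}
Expand both factors in the first line by Lemma \ref{lem.flow} with $k=2$. The two right sides then differ by at most $C\kappa\,\varpi(s,t)^{4/p}$. Moreover, Eq.\ (\ref{equ.euler}) with $k=3$ gives
\[
|a_{s,t}-b_{s,t}|\le C\|\psi\|\,\|\varphi^\sharp\|\,\varpi(s,t)^{4/p}.
\]
As $4/p>1$, the Riemann sums of $a-b$ tend to zero. The sewing lemma therefore yields $|a_{s,t}-b_{s,t}|\le C\kappa\,\varpi(s,t)^{4/p}$, and the claim follows.

\textbf{Step 2.} On a short interval, with $U=U_{s,t}$,
\[
\langle v,(U-I)f\rangle=\langle v-\psi,(U-I)f\rangle+\langle(U^*-I)\psi,f-\varphi\rangle+a_{s,t}.
\]
By Step 1 and Lemmas \ref{lem.flow}, \ref{lem.smooth} and \ref{lem.transport}, each term is at most $C[v][f]$ in modulus.

\textbf{Step 3.} Divide $[0,1]$ into at most $C\nu(\w)$ short intervals $[t_j,t_{j+1}]$. Then
\[
\langle v,(U_{0,1}-I)f\rangle=\sum_j\langle U_{0,t_j}^*v,\,(U_{t_j,t_{j+1}}-I)f\rangle .
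\]
Apply Step 2 to each term, and use $[U_{0,t_j}^*v]\le C\nu(\w)[v]$.
\end{proof}

The next proposition says that closed loops in $\R^d$, added to any small rough path, spread the frame over a whole unit neighbourhood. Its proof is in Appendix \ref{app.B}.

\begin{proposition}[Uniform controllability]\label{pro.minor}
There are a finite dimensional Euclidean space $E\subset C_c^\infty((0,1),\R^d)$, an open neighbourhood $\mathcal O$ of zero in $G_p$, and $r,c>0$ such that
\[
\operatorname{Leb}\{\xi\in E:|\xi|\le r,\ \Phi(u,\w+\xi)\in D\}\ge c\,m(D)
\]
for all $u\in N$, all $\w\in\mathcal O$ and all Borel sets $D\subset\pi^{-1}B(\pi u,1)$.
\end{proposition}

\section{A Markov Chain in a Random Environment}\label{sec.4}

In Subsection \ref{sub.4.1} we represent rolled fBM as a Markov chain on an enlarged space. In Subsection \ref{sub.4.2} we estimate the Dirichlet form of that chain.

\subsection{Splitting the noise}\label{sub.4.1}

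Fix $E$ and $\mathcal O$ as in Proposition \ref{pro.minor}. Let $\Omega:=G_p^{\mathbb Z}$, with shift $\theta$. For $\omega\in\Omega$ call the time $k$ \textit{good} if $\omega_k\in\mathcal O$. Let $J_n$ be the number of good times in $\{0,\dots,n-1\}$. The following lemma, proved in Appendix \ref{app.A}, contains everything we use about the law of the noise in the estimates below.

\begin{lemma}[Splitting]\label{lem.split}
There are a shift invariant probability $\PP$ on $\Omega$ and a non-degenerate centred Gaussian measure $\gamma$ on $E$ with the following properties.
\begin{enumerate}
\item If $\omega\sim\PP$ and $(\xi_k)\sim\gamma^{\otimes\mathbb Z}$ are independent, then the concatenation of the rough paths $\omega_k+\xi_k$ has the law of $\mathbf Z$.
\item $\nu(\omega_0)$ has moments of all orders.
\item $\PP(J_n\le cn)\le\exp(-cn^{\beta})$ for $n\ge1$, where $\beta=\min(1,2-2H)$.
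\end{enumerate}
\end{lemma}

Put $\Psi_k:=\Phi(\cdot,\omega_k+\xi_k)$, so that $u_{k+1}=\Psi_k(u_k)$. We write $\E$ for expectation over $\omega$ and $\E^\xi$ for expectation over $(\xi_k)$. Given $\omega$, the sequence $u_k$ is a Markov chain with transition operators
\[
P_kv:=\E^\xi[v\circ\Psi_k].
\]
Both $P_k$ and $P_k^*$ are Markov operators preserving $m$. By Proposition \ref{pro.minor},
\begin{equation}\label{equ.doeblin}
P_k(u,du')\ge c\,1_\Lambda(u,u')\,m(du')\qquad\text{if $k$ is good.}
\end{equation}
The pair $\zeta_k:=(\theta^k\omega,u_k)$ is a time homogeneous Markov chain on $\Omega\times N$ with invariant measure $\mu:=\PP\otimes m$. Let $\cP$ be its transition operator.

\begin{notation}
For $F\in L^2(\mu)$ write $F_k:=F(\theta^k\omega,\cdot)$, and for $\lambda>0$ put
\[
Q(F):=\langle F,(I-\cP)F\rangle=\tfrac12\,\E\,\E^\xi\|F_1\circ\Psi_0-F_0\|^2,\qquad Q_\lambda(F):=\lambda\|F\|^2+Q(F).
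\]
Functions on $N$ are regarded as functions on $\Omega\times N$. For $A\subset M$ let $\mathbf A:=\Omega\times\pi^{-1}A$.
\end{notation}

Our estimates will first be obtained for $\mu$-almost every starting point. The next lemma transfers them to every starting frame.

\begin{lemma}\label{lem.transfer}
Let $u_0\in N$ be fixed and $\omega\sim\PP$. For each $\eta>0$ there are $k$, a compact $A\subset M$ and a constant $C_\eta$ such that the law of $\zeta_k$ is at most $C_\eta\mu|_{\mathbf A}$ plus a measure of mass $\eta$. In particular, a shift invariant property of the path $(x_t)$ which holds almost surely for $\mu$-almost every $\zeta_0$ holds $\PP_x$-almost surely for every $x$.
\end{lemma}

\begin{proof}
Given $\omega$, each step maps measures absolutely continuous with respect to $m$ to measures of the same kind. By Eq.\ (\ref{equ.doeblin}), a good step makes a fixed proportion of any measure absolutely continuous. So the part of the law of $\zeta_k$ which is singular with respect to $\mu$ has mass at most $\E(1-c)^{J_k}$, and this tends to zero. Choose $k$ large and truncate the density of the absolutely continuous part.
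\end{proof}

\subsection{The two basic inequalities}\label{sub.4.2}

The form $Q$ sees the spatial oscillation of $F$ directly only at good times. The point of the next proof is that waiting for a good time has a cost which is polynomial in the waiting time, even if $M$ has exponential volume growth.

\begin{theorem}\label{the.key}
Let $F\in L^2(\mu)$. For every non-negative $K\in L^4(\PP)$,
\begin{equation}\label{equ.coercive}
\E\big(K\,[F_0]\big)\le C\|K\|_{L^4}\,Q(F)^{1/2}.
\end{equation}
For every $\varphi\in L^2(N)$,
\begin{equation}\label{equ.sector}
|\langle F,(I-\cP)\varphi\rangle|+|\langle\varphi,(I-\cP)F\rangle|\le C[\varphi]\,Q(F)^{1/2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $q_k^2:=\E^\xi\|F_{k+1}\circ\Psi_k-F_k\|^2$, so that $\E q_k^2=2Q(F)$. Let $\nu_k:=\nu(\omega_k)$, and note that $\E^\xi\nu(\omega_k+\xi_k)^2\le C\nu_k^2$. If $k$ is good, Eqs.\ (\ref{equ.doeblin}) and (\ref{equ.elem}) give
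\begin{equation}\label{equ.good}
[F_k]^2\le C\iint_\Lambda|F_k(u)-F_{k+1}(u')|^2\,dm\,dm\le Cq_k^2 .
\end{equation}

Write $\Psi_{0,n}:=\Psi_{n-1}\circ\dots\circ\Psi_0$. We telescope in two ways:
\begin{align*}
F_n\circ\Psi_{0,n}-F_0&=\sum_{k<n}(F_{k+1}\circ\Psi_k-F_k)\circ\Psi_{0,k},\\
F_n\circ\Psi_{0,n}-F_n&=\sum_{k<n}(F_n\circ\Psi_k-F_n)\circ\Psi_{0,k}.
\end{align*}
Subtract, take norms in $L^2(m)$, and apply $\E^\xi$. Since each $\Psi_{0,k}$ preserves $m$, Lemma \ref{lem.transport} gives
\[
\|F_0-F_n\|\le\sum_{k<n}q_k+C[F_n]\sum_{k<n}\nu_k .
\]
Take $n=\tau$, the first good time $\ge0$. Using $[F_0]\le[F_\tau]+C\|F_0-F_\tau\|$ and Eq.\ (\ref{equ.good}), we find
\[
[F_0]\le CW\sum_{k\ge0}1_{\{\tau\ge k\}}\,q_k,\qquad\text{where }W:=1+\sum_{k<\tau}\nu_k .
\]
By Lemma \ref{lem.split}, $\PP(\tau\ge k)\le\exp(-ck^\beta)$ and the $\nu_k$ have all moments. Hence $W$ has all moments, and H\"older's inequality gives
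\[
\E(K[F_0])\le C\|K\|_{L^4}\|W\|_{L^8}\sum_{k\ge0}\PP(\tau\ge k)^{1/8}\,(2Q(F))^{1/2}.
\]
This proves Eq.\ (\ref{equ.coercive}).

By the shift invariance of $\PP$,
\[
\langle F,(I-\cP)\varphi\rangle=\E\,\E^\xi\langle F_0,\varphi-\varphi\circ\Psi_0\rangle,\qquad
\langle\varphi,(I-\cP)F\rangle=\E\,\E^\xi\langle\varphi,F_1-F_1\circ\Psi_0\rangle .
\]
Theorem \ref{the.sector} bounds these by $C[\varphi]\,\E(\nu_0^2[F_0])$ and $C[\varphi]\,\E(\nu_{-1}^2[F_0])$ respectively. Now apply Eq.\ (\ref{equ.coercive}).
\end{proof}

We will use Theorem \ref{the.key} in the following form. Put $\bar F:=\E F_0\in L^2(N)$, and $\|\varphi\|_{1,\lambda}^2:=\lambda\|\varphi\|^2+\|\nabla\varphi\|^2$ for $\varphi\in H^1(M)$. Since $[\bar F]\le\E[F_0]$, Lemma \ref{lem.smooth} gives
\begin{align}
\|\bar F-S\bar F\|+\|S\bar F\|_{1,\lambda}&\le CQ_\lambda(F)^{1/2},\label{equ.I}\\
|\langle\varphi,(\lambda+I-\cP)F\rangle|&\le C\|\varphi\|_{1,\lambda}\,Q_\lambda(F)^{1/2}.\label{equ.II}
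\end{align}

\section{Green Operators, Capacities and Recurrence}\label{sec.5}

We now compare rolled fBM with Brownian motion. Subsection \ref{sub.5.1} treats Green operators and capacities, and Subsection \ref{sub.5.2} solves the type problem.

\subsection{Comparison with Brownian motion}\label{sub.5.1}

\begin{theorem}[Green operators]\label{the.green}
For all $f\in L^2(M)$ and $0<\lambda\le1$,
\begin{equation}\label{equ.green}
\sum_{n\ge0}(1+\lambda)^{-n-1}\langle f,T_nf\rangle\ \asymp\ \|f\|^2+\langle f,(\lambda-\Delta)^{-1}f\rangle .
\end{equation}
If $f\ge0$, then for all integers $t\ge1$,
\begin{equation}\label{equ.occ}
\sum_{n=0}^t\langle f,T_nf\rangle\ \asymp\ \|f\|^2+\int_0^t\langle f,e^{s\Delta}f\rangle\,ds .
\end{equation}
Here $\asymp$ means that the ratio lies between two positive constants which do not depend on $f$, $\lambda$ or $t$.
\end{theorem}

\begin{proof}
Denote the two sides of Eq.\ (\ref{equ.green}) by $r(\lambda)$ and $g(\lambda)$, and let $F:=(\lambda+I-\cP)^{-1}f$. Since $\langle f,\cP^nf\rangle=\langle f,T_nf\rangle$,
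\[
r(\lambda)=\langle f,F\rangle=Q_\lambda(F).
\]
Recall that $\langle f,(\lambda-\Delta)^{-1}f\rangle^{1/2}$ is the supremum of $\langle f,\varphi\rangle$ over $\|\varphi\|_{1,\lambda}\le1$. By Eq.\ (\ref{equ.I}),
\[
r(\lambda)=\langle f,S\bar F\rangle+\langle f,\bar F-S\bar F\rangle\le Cg(\lambda)^{1/2}r(\lambda)^{1/2},
\]
so $r\le Cg$. Conversely, Eq.\ (\ref{equ.II}) reads $|\langle\varphi,f\rangle|\le C\|\varphi\|_{1,\lambda}r(\lambda)^{1/2}$, which bounds the second term of $g(\lambda)$ by $Cr(\lambda)$. For the first term, use $f=\lambda F+(I-\cP)F$ and $\|(I-\cP)F\|^2\le2Q(F)$. This proves Eq.\ (\ref{equ.green}).

By the spectral theorem, the right side of Eq.\ (\ref{equ.occ}) is comparable to $g(1/t)$, and $g(\lambda/L)\le Lg(\lambda)$ for $L\ge1$. The left side has non-negative terms and is at most $4r(1/t)$, which gives the upper bound. For the lower bound let $t\ge L$ and $\lambda=L/t$. The terms with $n>t$ contribute to $r(\lambda)$ at most
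\[
e^{-L/4}r(\lambda/2)\le Ce^{-L/4}r(\lambda).
\]
Fix $L$ so that this is at most $r(\lambda)/2$. Then the left side of Eq.\ (\ref{equ.occ}) is at least $r(L/t)/2\ge cg(1/t)/L$. For $t<L$ the term $n=0$ suffices.
\end{proof}

With $f=1_A$, Eq.\ (\ref{equ.occ}) compares the mean occupation times of an arbitrary set $A$ of finite volume, for a uniform starting point in $A$.

\begin{definition}
For a compact set $A\subset M$, let $A^+$ be its closed $1$-neighbourhood, and put
\begin{align*}
\Cp(A)&:=\inf\{\|\nabla\varphi\|^2:\varphi\in C^\infty(M)\cap H^1(M),\ \varphi=1\text{ on }A\},\\
\Cp_H(A)&:=\int_A\PP_x(x_n\notin A\text{ for all }n\ge1)\,dx .
\end{align*}
\end{definition}

Since $M$ is complete, $\Cp$ is the usual Newtonian capacity.

\begin{theorem}[Capacities]\label{the.cap}
For every compact $A\subset M$,
\[
c\Cp_H(A)\le\Cp(A)\le C\Cp_H(A^+).
\]
\end{theorem}

\begin{proof}
Let $\sigma:=\min\{n\ge0:\zeta_n\in\mathbf A\}$, and let $h_\lambda(\zeta)$ be the expectation of $(1+\lambda)^{-\sigma}$ for the chain started at $\zeta$. It is dominated by $\sum_n(1+\lambda)^{-n}\cP^n1_{\mathbf A}$, so it lies in $L^2(\mu)$. The function $e_\lambda:=(\lambda+I-\cP)h_\lambda$ vanishes off $\mathbf A$. On $\mathbf A$ it decreases, as $\lambda\downarrow0$, to the probability of never returning to $\mathbf A$. Since $h_\lambda=1$ on $\mathbf A$,
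\begin{equation}\label{equ.cap}
Q_\lambda(h_\lambda)=\int e_\lambda\,d\mu\longrightarrow\Cp_H(A)\qquad(\lambda\downarrow0).
\end{equation}
If $\varphi=1$ on $A$, then $Q_\lambda(h_\lambda)=\langle\varphi,e_\lambda\rangle$. Eq.\ (\ref{equ.II}) therefore gives $Q_\lambda(h_\lambda)\le C\|\varphi\|_{1,\lambda}^2$, and the first inequality follows.

For the second, define $h_\lambda$ using $A^+$. Then $S\bar h_\lambda=1$ on $A$ by Lemma \ref{lem.smooth}, and $\|\nabla S\bar h_\lambda\|^2\le CQ_\lambda(h_\lambda)$ by Eq.\ (\ref{equ.I}). Let $\lambda\downarrow0$.
\end{proof}

\subsection{The type problem}\label{sub.5.2}

Recall that $M$ is parabolic if $\Cp(A)=0$ for all compact $A$, and that this is equivalent to the recurrence of Brownian motion \cite[Theorem 5.1]{Gr}.

\begin{theorem}[Type of fBM on a manifold]\label{the.type}
Let $M$ be uniformly curved, $H\in(1/4,1)$ and $x\in M$.
\begin{enumerate}
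\item If $M$ is parabolic, then $\PP_x$-almost surely the process $x_t$ visits every non-empty open set at arbitrarily large times.
\item If $M$ is not parabolic, then $\PP_x$-almost surely $\dist(x,x_t)\to\infty$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Let $A$ be a closed ball of positive radius, and let $h_\lambda$ be as in the previous proof. As $\lambda\downarrow0$, $h_\lambda$ increases to the probability $h$ of hitting $\mathbf A$. By Theorem \ref{the.cap} and Eq.\ (\ref{equ.cap}), $Q(h_\lambda)\to0$. Eq.\ (\ref{equ.coercive}) and Fatou's lemma show that $[h(\omega,\cdot)]=0$ for almost every $\omega$. Since $M$ is connected, $h(\omega,\cdot)$ is almost everywhere constant. It equals $1$ on $\pi^{-1}A$, so $h=1$ $\mu$-almost everywhere.

As $\mu$ is invariant, the Markov property at each time $n$ now shows that, from almost every starting point, the chain visits $\mathbf A$ infinitely often. Apply Lemma \ref{lem.transfer}, and let $A$ run through a countable family of balls whose interiors form a base of the topology.

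2. Positivity of capacity and the local Poincar\'e inequality give $\int_A|\varphi|\le C_A\|\nabla\varphi\|$ for every compact $A$ and all $\varphi\in H^1(M)$. By Lemma \ref{lem.smooth},
\begin{equation}\label{equ.hardy}
\int_{\pi^{-1}A}|v|\,dm\le C_A[v]\qquad\text{for all }v\in L^2(N).
\end{equation}
Let $F:=(\lambda+I-\cP^*)^{-1}1_{\mathbf A}\ge0$. By Eqs.\ (\ref{equ.hardy}) and (\ref{equ.coercive}),
\[
Q(F)\le Q_\lambda(F)=\langle1_{\mathbf A},F\rangle\le C_AQ(F)^{1/2}.
\]
Thus $Q(F)\le C_A$ uniformly in $\lambda$.

We must also control visits between integer times. Let $g(\zeta)$ be the probability that the path started at $\zeta$ meets $A$ during $[0,1]$. Given the driver $\w=\omega_0+\xi_0$, divide $[0,1]$ into at most $C\nu(\w)$ short intervals $[t_j,t_{j+1}]$. If the path meets $A$, then $x_{t_j}\in A^+$ for some $j$. Eq.\ (\ref{equ.hardy}) and Lemma \ref{lem.transport} give
\[
\sum_j\int F_0\,(1_{A^+}\circ\Phi_{0,t_j})\,dm\le C_A\sum_j[U_{0,t_j}^{-1}F_0]\le C_A\,\nu(\w)^2[F_0].
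\]
Take expectations and use Eq.\ (\ref{equ.coercive}) to obtain $\langle F,g\rangle\le C_A$. Letting $\lambda\downarrow0$,
\[
\sum_{n\ge0}\int_A\PP_y\big(x_t\in A\text{ for some }t\in[n,n+1]\big)\,dy=\sum_{n\ge0}\langle1_{\mathbf A},\cP^ng\rangle<\infty .
\]
By the Borel--Cantelli lemma, from almost every starting point in $\mathbf A$ the path eventually leaves $A$ for good. Exhaust $M$ by compact sets and apply Lemma \ref{lem.transfer}.
\end{proof}

Every classical test for parabolicity now applies to fBM. We record two, for which see \cite{Gr}. The second is the fractional version of Kakutani's theorem.

\begin{corollary}
Let $M$ be uniformly curved and $H\in(1/4,1)$.
\begin{enumerate}
\item If $\int^\infty r\,dr/\vol B(x,r)=\infty$, then fBM on $M$ is recurrent.
\item If $M$ is a non-compact simply connected surface, then fBM on $M$ is recurrent when $M$ is conformal to the plane, and transient when $M$ is conformal to the disc.
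\end{enumerate}
\end{corollary}

\begin{remark}
Both parts of Theorem \ref{the.type} fail without curvature. The first fails in $\R^2$ for $H>1/2$, and the second fails in $\R^3$ for $H<1/3$. These failures correspond to the two uses of the absence of flat directions, in Theorem \ref{the.sector} and in Proposition \ref{pro.minor} respectively.
\end{remark}

\section{Rates of Escape}\label{sec.6}

In this section we show that the distance travelled also follows the Brownian rules. We first work on a general uniformly curved manifold and then specialize to covering spaces.

\subsection{General estimates}

Let $p_t$ be the kernel of $e^{t\Delta}$, and let $\lambda_0(M)$ be the bottom of the spectrum of $-\Delta$.

\begin{theorem}\label{the.rates}
Let $M$ be uniformly curved and $H\in(1/4,1)$.
\begin{enumerate}
\item For all $\varphi\in H^1(M)$ and $n\ge1$,
\[
\int_M\E_x|\varphi(x_n)-\varphi(x)|^2\,dx\le Cn\|\nabla\varphi\|^2 .
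\]
\item Suppose $\sup_xp_t(x,x)\le Ct^{-D/2}$ for $t\ge1$, where $D>0$. Then for all $y,z\in M$ and $n\ge1$,
\[
\int_{B(y,1)}\PP_x\big(x_n\in B(z,1)\big)\,dx\le Cn^{-D/2}.
\]
\item If $\lambda_0(M)>0$, there is $\ell>0$ such that $\liminf_{t\to\infty}\dist(x,x_t)/t\ge\ell$ holds $\PP_x$-almost surely for every $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Start the chain from $\mu$ and put $g:=(\cP-I)\varphi$. Then $\varphi(x_n)-\varphi(x_0)$ is $\sum_{k<n}g(\zeta_k)$ plus a sum of $n$ orthogonal martingale differences. Each of these has squared norm at most $2Q(\varphi)\le C\|\nabla\varphi\|^2$, by Eq.\ (\ref{equ.sector}) with $F=\varphi$.

Let $\lambda=1/n$ and $F:=(\lambda+I-\cP)^{-1}g$. Since $Q_\lambda(F)=\langle F,g\rangle$, Eq.\ (\ref{equ.sector}) gives $Q_\lambda(F)\le C\|\nabla\varphi\|^2$. Moreover,
\[
\sum_{k<n}g(\zeta_k)=\lambda\sum_{k<n}F(\zeta_k)+F(\zeta_0)-F(\zeta_n)+\sum_{k<n}\big(F(\zeta_{k+1})-\cP F(\zeta_k)\big).
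\]
The norm of the right side is at most $3\|F\|+(2nQ(F))^{1/2}\le C(nQ_\lambda(F))^{1/2}$.

2. The operators $P_k$ and $P_k^*$ are contractions of $L^1(m)$ and $L^2(m)$. If $k$ is good and $P$ is either of them, Eqs.\ (\ref{equ.doeblin}) and (\ref{equ.elem}) give
\begin{equation}\label{equ.loss}
\|v\|^2-\|Pv\|^2=\iint|v(u')-Pv(u)|^2\,P(u,du')\,m(du)\ge c[v]^2 .
\end{equation}
Apply $\|\varphi\|^2\le2t\|\nabla\varphi\|^2+\|e^{t\Delta}\varphi\|^2$ to $\varphi=Sv$. By Lemma \ref{lem.smooth},
\[
\|v\|^2\le C\big(t[v]^2+t^{-D/2}\|v\|_{L^1}^2\big)\qquad\text{for }t\ge1 .
\]
Let $A$ be compact. Choosing $t$ suitably, we obtain $[v]^2\ge c_A\|v\|^{2+4/D}$ whenever $\|v\|_{L^1}\le\vol A$ and $\|v\|^2\le\vol A$. So in a good step the quantity $Y=\|v\|^2$ decreases by at least $c_AY^{1+2/D}$. Consequently
\begin{equation}\label{equ.nash}
\|P_{n-1}^*\cdots P_0^*1_A\|^2+\|P_0\cdots P_{n-1}1_A\|^2\le C_A(1+J_n)^{-D/2},
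\end{equation}
where the constant depends on $A$ only through an upper bound for its volume.

Now split $\langle1_{B(y,1)},P_0\cdots P_{n-1}1_{B(z,1)}\rangle$ at time $\lfloor n/2\rfloor$, and use the Cauchy--Schwarz inequality and Eq.\ (\ref{equ.nash}). By Lemma \ref{lem.split}, both halves contain at least $cn$ good times, except with probability $C\exp(-cn^\beta)$. Taking expectations proves the claim.

3. Here $\|Sv\|\le C\|\nabla Sv\|$, so $\|v\|\le C[v]$. By Eq.\ (\ref{equ.loss}), each good step contracts $L^2(m)$ by a factor $1-c$. Fix $o\in M$. Bounded geometry gives $\vol B(o,r)\le Ce^{Cr}$, so for compact $A$,
\[
\int_A\PP_y\big(x_n\in B(o,\ell n)\big)\,dy\le C_A\Big((1-c)^{cn}e^{C\ell n}+e^{-cn^\beta}\Big).
\]
This is summable if $\ell$ is small, with $\ell$ independent of $A$. During $[n,n+1]$ the path moves by at most $C\nu(\omega_n+\xi_n)$, which is almost surely $o(n)$. The Borel--Cantelli lemma and Lemma \ref{lem.transfer} finish the proof.
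\end{proof}

\subsection{Covering spaces}

Let $M\to M_0$ be a regular cover of a compact manifold, with infinite deck group $\Gamma$. We use three classical results. First, $M$ is parabolic exactly when $\Gamma$ has a subgroup of finite index isomorphic to $\mathbb Z$ or $\mathbb Z^2$. Second, if $\Gamma$ has polynomial growth, then for some $D\ge1$ we have $\vol B(x,r)\asymp r^D$ and $\sup_xp_t(x,x)\le Ct^{-D/2}$ for $r,t\ge1$. For both see \cite{VSC}. Third, $\lambda_0(M)>0$ if $\Gamma$ is non-amenable \cite{Br}.

\begin{corollary}\label{cor.cover}
Let $M_0$ be as in Example \ref{exa.cover}, and let $H\in(1/4,1)$ and $x\in M$.
\begin{enumerate}
\item Fractional Brownian motion on $M$ is recurrent if $\Gamma$ is virtually $\mathbb Z$ or $\mathbb Z^2$. In every other case it tends to infinity.
\item If $\Gamma$ has polynomial growth, then
\[
\lim_{L\to\infty}\liminf_{n\to\infty}\PP_x\big(L^{-1}\sqrt n\le\dist(x,x_n)\le L\sqrt n\big)=1 .
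\]
\item If $\Gamma$ is non-amenable, then $\liminf_{t\to\infty}\dist(x,x_t)/t>0$ almost surely.
\end{enumerate}
\end{corollary}

\begin{proof}
Items 1 and 3 follow from Theorems \ref{the.type} and \ref{the.rates}. For item 2, fix $o\in M$ and a compact set $A$.

Apply item 1 of Theorem \ref{the.rates} to a $1/r$-Lipschitz function $\varphi$ which equals $1$ on $B(o,r)$ and $0$ off $B(o,2r)$. This gives
\[
\int_{B(o,r)}\PP_y(\dist(y,x_n)>3r)\,dy\le Cnr^{D-2}.
\]
The integrand is $\Gamma$-invariant. For large $r$, the ball contains at least $cr^D$ translates of a fixed bounded fundamental domain. Hence
\[
\int_A\PP_y(\dist(y,x_n)>3r)\,dy\le C_A\,n/r^2 .
\]
On the other hand, Eq.\ (\ref{equ.nash}), the Cauchy--Schwarz inequality and Lemma \ref{lem.split} give, for $r\ge1$,
\[
\int_A\PP_y\big(x_n\in B(o,r)\big)\,dy\le C_A\big((r/\sqrt n)^{D/2}+e^{-cn^\beta}\big).
\]
Take $r$ to be a large multiple of $\sqrt n$ in the first estimate and a small multiple in the second. This proves the assertion for the initial measure $\mu|_{\mathbf A}$. By Lemma \ref{lem.transfer} it holds under $\PP_x$ up to an error $\eta$, because the displacement during the first $k$ steps does not depend on $n$. Since $\eta$ is arbitrary, the proof is complete.
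\end{proof}

\appendix

\section{Proof of Lemma \ref{lem.split}}\label{app.A}

For a compactly supported step function $f:\R\to\R^d$, write $Z(f):=\int f\cdot dZ$. Then
\begin{equation}\label{equ.spec}
\Var Z(f)=c_H\int|\hat f(\tau)|^2|\tau|^{1-2H}\,d\tau .
\end{equation}

\textbf{Step 1: the splitting.} Let $h=\sum_kh_k(\cdot-k)$ be a finite sum with $h_k\in E$. The summands have disjoint supports and $E$ is finite dimensional, so
\[
\int|\hat h(\tau)|^2|\tau|^{1+2H}d\tau\le C\|h\|_{H^2}^2\le C\sum_k|h_k|^2 .
\]
By Plancherel's theorem, the Cauchy--Schwarz inequality and Eq.\ (\ref{equ.spec}),
\begin{equation}\label{equ.CM}
\Big|\int f\cdot dh\Big|^2\le C\,\Var Z(f)\sum_k|h_k|^2 .
\end{equation}
Let $\xi_k$ be independent with law $\gamma=N(0,\varepsilon^2I_E)$, and put $\Xi:=\sum_k\xi_k(\cdot-k)$. By duality in $\ell^2(\mathbb Z,E)$, Eq.\ (\ref{equ.CM}) gives $\Var\Xi(f)\le C\varepsilon^2\Var Z(f)$. Fix $\varepsilon$ so that $C\varepsilon^2\le1/2$.

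There is then a continuous centred Gaussian process $Y$, independent of $\Xi$, with $Y_0=0$ and
\begin{equation}\label{equ.Y}
\Var Y(f)=\Var Z(f)-\Var\Xi(f)\ \in\ \big[\tfrac12\Var Z(f),\ \Var Z(f)\big].
\end{equation}
Its increments are stationary under integer shifts, and $Y+\Xi$ is an fBM.

By Eqs.\ (\ref{equ.CM}) and (\ref{equ.Y}), $E$ lies in the Cameron--Martin space of $Y|_{[0,1]}$. The law of $Z|_{[0,1]}$ is therefore a mixture of measures equivalent to the law of $Y|_{[0,1]}$, so the two laws are equivalent. It follows that the increments of $Y$ on $[k,k+1]$ have a dyadic lift $\omega_k$, and that
\[
p_0:=\PP(\omega_0\in\mathcal O)>0 .
\]
The dyadic interpolations of $\xi_k$ converge in $1$-variation, so the lift of $Y+\Xi$ on $[k,k+1]$ is $\omega_k+\xi_k$. This proves item 1. Item 2 follows by translating $\omega_0+\xi_0$ by $-\xi_0$.

\textbf{Step 2: a covariance bound.} We claim that, for step functions $f_k$ supported in $[k,k+1]$,
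\begin{equation}\label{equ.cov}
\Var Z\Big(\sum_{k<n}f_k\Big)\le Cn^{1-\beta}\sum_{k<n}\Var Z(f_k).
\end{equation}
This is clear for $H=1/2$. For $H<1/2$ we have
\[
\Var Z(f)=c\iint|f(s)-f(t)|^2|s-t|^{2H-2}\,ds\,dt .
\]
For almost every $(s,t)$, at most two of the differences $f_k(s)-f_k(t)$ are non-zero. So Eq.\ (\ref{equ.cov}) holds with $C=2$.

For $H>1/2$, the covariance of $Z(f_k)$ and $Z(f_l)$ is $c\iint f_k(s)\cdot f_l(t)|s-t|^{2H-2}ds\,dt$. A function $g\in C^1([k,k+1],\R^d)$ has an extension to $\R$ with $H^1$ norm at most $C\|g\|_{C^1}$. By Eq.\ (\ref{equ.spec}),
\[
\Big|\int f_k\cdot g\Big|\le C\|g\|_{C^1}(\Var Z(f_k))^{1/2}.
\]
If $|k-l|\ge2$, the kernel and its derivatives are $O(|k-l|^{2H-2})$ on the product of the two intervals. Applying the last bound in each variable shows that the correlation of $Z(f_k)$ and $Z(f_l)$ is at most $C|k-l|^{2H-2}$ in modulus. The Schur test now gives Eq.\ (\ref{equ.cov}). By Eq.\ (\ref{equ.Y}), the same estimate holds for $Y$ with twice the constant.

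\textbf{Step 3: counting good times.} We use the following inequality \cite[Theorem 1(i)]{CDP}. Let $(X_0,\dots,X_{n-1})$ be a centred Gaussian vector, divided into finite dimensional blocks, whose covariance is at most $q$ times its block diagonal part. Then
\[
\E\prod_kg_k(X_k)\le\prod_k\big(\E\,g_k(X_k)^q\big)^{1/q}
\]
for all measurable $g_k\ge0$.

By Step 2 this applies with $q=Cn^{1-\beta}$ to any finite families of increments of $Y$ in the intervals $[k,k+1]$. By martingale convergence it extends to bounded functions of all the increments in these intervals. Taking $g_k=\exp(-q^{-1}1_{\mathcal O}(\omega_k))$ gives
\[
\E\,e^{-J_n/q}\le\big(1-(1-e^{-1})p_0\big)^{n/q}\le e^{-p_0n/(2q)} .
\]
Hence $\PP(J_n\le p_0n/4)\le e^{-p_0n/(4q)}$, which is item 3. \hfill\rule{0.5em}{0.5em}

\section{Proof of Proposition \ref{pro.minor}}\label{app.B}

For $h\in H_0^1([0,1],\R^d)$, let $\Phi(u,h)$ be the endpoint of the solution of Eq.\ (\ref{equ.roll}) driven by $h$. It is a $C^1$ function of $h$.

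\textbf{Step 1: a single limit.} Let $M'$ be a limit as in Definition \ref{def.uc}, so that $N'$ is its holonomy bundle. We claim that for any $u,u'\in N'$ there is $h\in C_c^\infty((0,1),\R^d)$ such that $\Phi(u,h)=u'$ and $\Phi(u,\cdot)$ is a submersion at $h$.

Consider the complete vector fields $W_i:=(V_i,e_i)$ on $N'\times\R^d$. Any two frames in $N'$ are joined by a horizontal curve. Moreover, the restricted affine holonomy group of a complete manifold of dimension at least two with irreducible restricted holonomy contains all translations \cite[Chapter IV, Section 7]{KN}. Apply this to the de Rham factors of the universal cover of $M'$, none of which is Euclidean. It follows that every vector of $\R^d$ is the total increment of a driver whose solution returns to its initial frame.

Thus any two points of $N'\times\R^d$ are joined by a trajectory of the system $(W_i)$. By Sussmann's orbit theorem \cite{Su}, $N'\times\R^d$ is a single orbit of these fields. In other words, it is covered by the images of the countably many maps
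\[
(t_1,\dots,t_k)\longmapsto e^{t_kW_{i_k}}\circ\dots\circ e^{t_1W_{i_1}}(u,0).
\]
By Sard's theorem, one of these maps is a submersion at some point. Appending further factors, we may assume that its value at this point is $(u',0)$.

Let $\rho_j$ be a smooth function which rises from $0$ to $1$ within a compact subinterval of $((j-1)/k,j/k)$ and is constant on either side. The displayed map is the endpoint map for the drivers $h=\sum_jt_j\rho_je_{i_j}$, and its $\R^d$ component is the linear map $h\mapsto h(1)$. Restricting to the kernel of this linear map proves the claim.

\textbf{Step 2: uniformity.} Choose increasing finite dimensional spaces $E_n\subset C_c^\infty((0,1),\R^d)$ whose union is dense in $H_0^1$, and give them the $H_0^1$ norm. We claim that for some $n$ the following holds. For every $(u,u')\in\Lambda$ there is $h\in E_n$, with $|h|\le n$ and $\Phi(u,h)=u'$, at which the differential of $\Phi(u,\cdot)|_{E_n}$ has a right inverse of norm at most $n$. Here $N$ carries the metric defined by the canonical and connection forms.

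Suppose not, and let $(u_n,u_n')$ be a counterexample for each $n$. Along a subsequence, $(N,u_n,u_n')$ converges to some $(N',u,u')$. Take $h$ from Step 1. By density and the implicit function theorem we may assume that $h\in E_k$ for some $k$, and that $\Phi(u,\cdot)|_{E_k}$ is a submersion at $h$. Near $h$, the maps $\Phi(u_n,\cdot)|_{E_k}$ converge to this map in $C^1$. The implicit function theorem then gives $h_n\to h$ with $\Phi(u_n,h_n)=u_n'$ and with bounded right inverses. For large $n$ this is a contradiction.

\textbf{Step 3: rough perturbations.} Take $E=E_n$ and $r=n+1$. The path $\Phi_{0,t}(u,\w+\xi)$ solves a rough differential equation driven by $\w$, in which $\xi$ is a smooth parameter of the drift. For $|\xi|\le r$ and $\w$ near zero, it passes through a bounded number of the uniform charts used in Lemma \ref{lem.flow}.

We use the smoothness of rough flows and their continuity in the driver \cite[Chapter 11]{FV}. The maps $\xi\mapsto\Phi(u,\w+\xi)$ are bounded in $C^2$ on $\{|\xi|\le r\}$, and they converge in $C^1$ to $\Phi(u,\cdot)$ as $\w\to0$. Both statements are uniform in $u$.

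Given $(u,u')\in\Lambda$, take $h$ from Step 2, and split $E$ into the kernel of the differential at $h$ and its orthogonal complement. Apply the inverse function theorem in the complementary variables, and integrate over a small ball in the kernel. For $\w$ in a neighbourhood $\mathcal O$ of zero, this shows that the image of Lebesgue measure on $\{|\xi|\le r\}$ dominates $c\,m$ on a neighbourhood of $u'$. Neither $\mathcal O$ nor $c$ depends on $(u,u')$. These neighbourhoods cover $\pi^{-1}B(\pi u,1)$, which proves the proposition. \hfill\rule{0.5em}{0.5em}

\end{document}
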